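\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\dd}{\partial}
\newcommand{\rd}{{\rm d}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\newcommand{\msn}{\par\medskip\noindent}
\newcommand{\sect}[1]{\par\bigskip\bigskip\centerline{\bf #1}\nobreak\bigskip\noindent}
\begin{document}
\title[Canonical structure of $\mu$-constant strata]
{On the canonical complex structure of $\mu$-constant strata}
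\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Using Frobenius manifolds, Hertling defined a canonical complex structure on the $\mu$-constant stratum of an isolated hypersurface singularity, and hence on the moduli space of marked singularities. We show that this structure need not be reduced, and determine which local structures occur. In any fixed number of variables greater than two they are, up to smooth factors, exactly the germs of schemes of finite type over $\Q$, with arbitrary nilpotents. For the proof we characterize the points of the stratum with values in Artin rings by the position of the Brieskorn lattice relative to the $V$-filtration. We then identify the strata of certain superisolated singularities, up to smooth factors, with Severi schemes of plane curves.
\end{abstract}
\maketitle
\centerline{\bf Introduction}
\bigskip\noindent
Let $f:(\C^{n+1},0)\to(\C,0)$ have an isolated critical point, with Milnor number $\mu$ and exponents $0<\al_1\les\cdots\les\al_{\mu}<n+1$. Let $(M,0)$ be the base of a semiuniversal unfolding. The {\it $\mu$-constant stratum} $S_{\mu}\subset M$ consists of the parameters for which the function has a critical point with Milnor number $\mu$ and critical value $0$. Its dimension is the modality of $f$, see \cite{Ga}. As a reduced space it is smooth if $n=1$ or if $f$ is weighted homogeneous, see \cite{Wa1}, \cite{Var}. Luengo \cite{Lu} discovered that it can be singular for $n=2$, see also \cite{St}.

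The constancy of a number only defines a set. Natural {\it equations} for this set were found by Hertling \cite[Chapter 12]{He1}. By \cite{SK}, \cite{Sa2}, the base $M$ is a Frobenius manifold. It has an Euler field $E$ and flat coordinates $s_1,\dots,s_{\mu}$ such that $\dd_{s_1}$ is the unit and $[\dd_{s_i},E]=(1+\al_1-\al_i)\dd_{s_i}$. Write $E\circ\dd_{s_i}=\sum_kb_{i,k}\,\dd_{s_k}$. The equations are
$$b_{i,k}=0\quad\hbox{for}\quad\al_k<\al_i+1.\leqno(0.1)$$
The resulting complex structure is independent of the choices, and is called the {\it canonical complex structure}. From now on $S_{\mu}=S_{\mu}(f)$ denotes the germ with this structure. The moduli space of marked singularities is locally isomorphic to $S_{\mu}$, and the moduli space of right equivalence classes is locally a finite quotient of it, see \cite{He1}, \cite{He2}.

The equations (0.1) involve a primitive form and can rarely be written down. To our knowledge it has not been known whether they always generate a radical ideal. (The infinitesimal Torelli theorem, for example, is stated in \cite{GH} for the reduced structure.) We answer this question by determining all the possible local structures. Say that two germs of complex spaces have the {\it same type} if they become isomorphic after multiplication by smooth germs.
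\msn
{\bf Theorem~1.} {\it Fix $n\ges 2$. A germ of a complex space has the same type as $S_{\mu}(f)$ for some $f$ in $n+1$ variables if and only if it has the same type as $(Z_{\C}^{\rm an},z)$ for some scheme $Z$ of finite type over $\Q$ and some $z\in Z(\C)$.}
\par\medskip
Let $\Om_f=\Om^{n+1}/\rd f\wedge\Om^n$, with the filtration $V$ induced by the Gauss-Manin system. The Zariski tangent space of $S_{\mu}$ is
$$T_f=\{\phi\in\C\{x\}/(\dd f)\mid\phi\,V^{\al}\Om_f\subset V^{\al+1}\Om_f\ \hbox{for all}\ \al\},\leqno(0.2)$$
see Remark~1.4\,(ii). This space was used by Varchenko and Chmutov \cite{VC} to bound the tangent cone of the stratum.
\msn
{\bf Corollary~1.} {\it The canonical complex structure is not always reduced. For any $e\ges 1$ and $m\ges 2$, there is a surface singularity $f$ such that $(S_{\mu})_{\rm red}$ is smooth, the nilradical of $\OO_{S_{\mu},0}$ has nilpotency index $m$, and $\dim T_f$ exceeds the modality by $e$.}
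\par\medskip
The first step is to find the functor represented by $S_{\mu}$. A deformation $F$ of $f$ over a local Artin ring $A$ has a Brieskorn lattice $H''_F$ inside a Gauss-Manin system $G_F$. The exponential operator of \cite{LLS}, \cite{Sa4} identifies $G_F$ with $G_f\otimes A$, so that $G_F$ has a $V$-filtration for {\it every} $F$. We call $F$ {\it $V$-constant} if the reduction maps
$$H''_F\cap V^{\al}G_F\to H''_f\cap V^{\al}G_f\quad(\al\in\Q)\leqno(0.3)$$
are surjective.
\msn
{\bf Theorem~2.} {\it A morphism $\Spec A\to(M,0)$ factors through $S_{\mu}$ if and only if the induced deformation of $f$ is $V$-constant.}
\par\medskip
The main step is to compute this functor for a large class of singularities.
\msn
{\bf Theorem~3.} {\it Let $n=2$, and $f=f_d+f_{d+1}+\cdots$ with $f_j$ homogeneous of degree $j$ and $d\ges 13$. Assume that the curve $C=\{f_d=0\}\subset\PP^2$ has only nodes and ordinary cusps, and that $f_{d+1}$ vanishes at none of them. A deformation $F$ of $f$ over $A$ is $V$-constant if and only if, after a translation of the variables by elements of the maximal ideal of $A$, the following holds\/$:$}
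$$\begin{gathered}\hbox{$F$ has no terms of degree $<d$, and}\\ \hbox{$\{F_d=0\}$ is a locally trivial deformation of $C$.}\end{gathered}\leqno(0.4)$$

The functions in Theorem~3 are superisolated. The idea of using them to carry pathologies from plane curves to the reduced stratum is Luengo's \cite{Lu}. The curves needed for Theorem~1 are supplied by Vakil's theorem on Murphy's law \cite{Vak}. The difficulty is that the Milnor number, the topological type, and the equimultiplicity theorem \cite{FP} give no information over an Artin ring. We prove the sufficiency of (0.4) using the strictness of direct images of Hodge modules. For the necessity we evaluate two kinds of explicit formal periods. We do not decide whether the canonical structure is always reduced for $n=1$.

Section~1 contains the proofs of Theorem~2 and of the ``only if'' part of Theorem~1. Section~2 gives a sufficient condition for $V$-constancy in any dimension. Theorem~3 is proved in Section~3, and the proof of Theorem~1 is completed in Section~4.

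\sect{1. Brieskorn lattices over Artin rings}
In this section we describe the functor of points of $S_{\mu}$, and deduce that the type of $S_{\mu}$ is defined over $\Q$.
\msn
{\bf Notation~1.1.} Throughout, $A$ is a local Artin $\C$-algebra with maximal ideal $\mm_A$ and residue field $\C$. Inductions on its length use a quotient $\bar A=A/(\ep)$ with $\ep\ne 0$ and $\ep\mm_A=0$. Let $\Om^j$ be the germs of holomorphic $j$-forms at $0\in\C^{n+1}$, and put $\Om^j_A=\Om^j\otimes A$, $\rd x=\rd x_0\wedge\cdots\wedge\rd x_n$. A {\it deformation} of $f$ is an element $F\in\C\{x\}\otimes A$ which is congruent to $f$ modulo $\mm_A$. Set
$$H''_F=\Om^{n+1}_A[[u]]\big/(u\rd-\rd F\wedge)\,\Om^n_A[[u]],\qquad G_F=H''_F[u^{-1}].$$
These are the $u$-adic completions of the usual objects, where $u=\dd_t^{-1}$. The partial derivatives of $f$ form a regular sequence. Hence $H''_F$ is free of rank $\mu$ over $A[[u]]$, its formation commutes with base change, and $H''_f/uH''_f=\Om_f$. We have the operators
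$$t=F+u^2\dd_u,\qquad\theta=\dd_tt=u^{-1}t.$$

Let $G$ be a finite-dimensional $\C((u))$-vector space with a regular connection $\theta$ having rational exponents. Then $V^{\al}G$ is the completed sum of the generalized eigenspaces of $\theta$ with eigenvalues $\ges\al$. This is the unique discrete decreasing filtration by $\theta$-stable $\C[[u]]$-lattices such that $uV^{\al}=V^{\al+1}$ and $\theta-\al$ is nilpotent on $\Gr_V^{\al}$. We shall often use the following fact:
$$\hbox{a $\C((u))$-linear map commuting with $\theta$ preserves $V$.}\leqno(1.1.1)$$
This applies to $G_f$. For the induced filtration on $\Om_f$ we have $\dim V^{\al}\Om_f=\#\{i\mid\al_i\ges\al\}$, see \cite{ScSt}.

As $f-F$ is nilpotent, $e^{(f-F)/u}$ is a finite sum. Multiplication by it transforms $u\rd-\rd F\wedge$ into $u\rd-\rd f\wedge$, and $F+u^2\dd_u$ into $f+u^2\dd_u$. As in \cite{LLS} and \cite[Proposition~1.3]{Sa4}, we obtain an isomorphism
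$$\Phi=e^{(f-F)/u}:G_F\to G_f\otimes A\leqno(1.1.2)$$
commuting with $\theta$. So $G_F$ is regular, and $\Phi(V^{\al}G_F)=V^{\al}G_f\otimes A$.

It follows from (1.1.1) that $V$-constancy passes to quotients of $A$. It also follows that $V$-constancy is unaffected by coordinate changes over $A$ which are the identity modulo $\mm_A$.
\msn
{\bf Lemma~1.2.} {\it The following conditions are equivalent.

{\rm(a)} $F$ is $V$-constant.

{\rm(b)} $H''_F\cap V^{\al}G_F\to V^{\al}\Om_f$ is surjective for every $\al>0$.

{\rm(c)} $H''_F$ has an $A[[u]]$-basis $v_1,\dots,v_{\mu}$ with $v_i\in V^{\al_i}G_F$.

\noindent A basis as in {\rm(c)} will be called adapted. It satisfies}
$$V^{\al}G_F=\textstyle\bigoplus_i\,u^{\lceil\al-\al_i\rceil}A[[u]]\,v_i.\leqno(1.2.1)$$
\msn
{\it Proof.} Clearly (a) implies (b), and (b) implies (c) by Nakayama's lemma. Assume (c). If $A=\C$, a dimension count shows that the $v_i$ give a basis of $\Gr_V\Om_f$. They therefore give a basis of the torsion-free graded $\C[u]$-module $\Gr_VH''_f$, and (1.2.1) follows. For general $A$, the right-hand side of (1.2.1) is an $A$-submodule of $V^{\al}G_F\cong V^{\al}G_f\otimes A$ which maps onto $V^{\al}G_f$. Equality holds because $\mm_A$ is nilpotent. Finally (1.2.1) implies (a).
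\msn
{\bf 1.3.~Proof of Theorem~2.} We use the following output of the construction of the Frobenius structure, see \cite{Sa2} and \cite[Chapter~11]{He1}. The flat fields $\dd_{s_i}$ correspond to a basis $v_1,\dots,v_{\mu}$ of the Brieskorn lattice of the semiuniversal unfolding such that
$$\theta v_i=\al_iv_i+u^{-1}\textstyle\sum_kb_{i,k}v_k,\qquad u\,\dd_{s_j}v_i\in\sum_k\OO_{M,0}\,v_k,\leqno(1.3.1)$$
and such that the restrictions $v_i^0$ to $s=0$ form an adapted basis of $H''_f$. Put
$$U=\textstyle\bigoplus_i\,u^{-1}\C[u^{-1}]\,v_i^0.$$
By (1.2.1), the decomposition $G_f=H''_f\oplus U$ is compatible with $V$.

Let $F$ be induced by $\Spec A\to(M,0)$, and denote the pull-backs of $v_i$, $b_{i,k}$ by the same letters. We have
$$\Phi(v_i)\equiv v_i^0\ \ {\rm mod}\ \ U\otimes A,\leqno(1.3.2)$$
as in \cite[(2.2.1)]{Sa4}. Indeed, $\Phi$ is also defined over $\C[[s]]$, where it commutes with the $\dd_{s_j}$. So the Taylor coefficients of $\Phi(v_i)$ are the $\dd_s^{\nu}v_i|_{s=0}/\nu!$, and these lie in $U$ for $\nu\ne 0$ by (1.3.1).

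Suppose that (0.1) holds in $A$. Let $W^{\al}$ be the right-hand side of (1.2.1). The formula
$$(\theta-\al_i-j)\,u^jv_i=\textstyle\sum_{\al_k\ges\al_i+1}b_{i,k}\,u^{j-1}v_k$$
shows that $W^{\al}$ is $\theta$-stable, and that $\theta-\al$ is nilpotent on $\Gr_W^{\al}$. Hence $W=V$, and the basis $(v_i)$ is adapted. So $F$ is $V$-constant.

Conversely, suppose that $F$ is $V$-constant. Let $\rho:H''_F\to H''_f\otimes A$ be $\Phi$ followed by the projection along $U\otimes A$. This is a map of flat $A$-modules which is bijective modulo $\mm_A$, so it is bijective. It sends $H''_F\cap V^{\al}$ into $(H''_f\cap V^{\al})\otimes A$. The latter map is surjective modulo $\mm_A$ by (0.3), and hence is surjective. By (1.3.2) we get
$$v_i=\rho^{-1}(v_i^0)\in V^{\al_i}G_F.$$
Thus (1.2.1) holds for this basis. Since $\theta v_i\in V^{\al_i}G_F$, the first formula of (1.3.1) now gives (0.1). Theorem~2 is proved.
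\msn
{\bf Remarks~1.4.} (i) Let $P$ be a finite-dimensional affine space of polynomials containing $f$, whose tangent space maps onto $\C\{x\}/(\dd f)$. The unfolding over $(P,f)$ is induced by a submersion $(P,f)\to(M,0)$. The inverse image $S_P$ of $S_{\mu}$ has the same type as $S_{\mu}$. By Theorem~2, its $A$-points are exactly the $V$-constant $A$-points of $(P,f)$.
\smallskip

(ii) Let $A=\C[\ep]/(\ep^2)$ and $F=f+\ep\phi$. Then $\Phi(H''_F)$ consists of the elements
$$[\om]-\ep u^{-1}[\phi\,\om]+\ep[\om']\quad\hbox{with}\quad\om,\om'\in\Om^{n+1}[[u]].$$
So $F$ is $V$-constant if and only if $\phi V^{\al}\Om_f\subset V^{\al+1}\Om_f$ for all $\al$. This gives (0.2).
\smallskip

(iii) For a new variable $y$, the map $\om\mapsto\om\wedge\rd y$ identifies $H''_F$ with $H''_{F+y^2}$, and shifts $\theta$ by $1/2$. Hence $S_{\mu}(f+y^2)\cong S_{\mu}(f)$.
\msn
{\bf Proposition~1.5.} {\it For any $f$ there are a scheme $T$ of finite type over $\Q$ and a point $\tau\in T(\C)$ such that $S_{\mu}(f)$ has the same type as $(T_{\C}^{\rm an},\tau)$.}
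\msn
{\it Proof.} For $N\gg 0$ let $P$ be the affine space over $\Q$ of the polynomials $\sum_ix_i^N+(\hbox{terms of degree}<N)$. By finite determinacy we may assume $f\in P(\C)$. After adding a general form of degree $N-1$, we may also assume by Bertini's theorem that $0$ is the only singular point of the affine hypersurface $f=0$.

For a $\Q$-algebra $R$ and $F\in P(R)$, define $K_F$ in the same way as $H''_F$, but with polynomial forms and modulo $u^{n+2}$. This is a free $R[u]/(u^{n+2})$-module with basis $x^{\nu}\rd x$ $(0\les\nu_i\les N-2)$, and $t$ acts on it $R$-linearly. Let $T$ be the scheme of the tuples $(F,v_1,\dots,v_{\mu})$ such that the $v_i$ form a basis of a direct summand of $K_F$ and
$$tv_i\in\textstyle\sum_k\,u^{\max(0,\lceil\al_i+1-\al_k\rceil)}R[u]\,v_k.\leqno(1.5.1)$$
It is of finite type over $\Q$. Note that the powers of $u$ in (1.5.1) have exponents at most $n+2$.

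Let $F\in P(A)$ reduce to $f$. Filtering by powers of $u$, we see that $K_F$ is the direct sum of the corresponding local modules at the critical points $p$ of $f$, and that $t-f(p)$ is nilpotent on the summand at $p$. So the generalized kernel of $t$ is $H''_F/u^{n+2}H''_F$. In particular, an adapted basis of $H''_F$, if there is one, defines an $A$-point of $T$. Let $\tau$ be the point defined by an adapted basis of $H''_f$.

Conversely, take an $A$-point of $T$ lying over $\tau$. The operator $t$ is nilpotent on the span of the $v_i$, since this is true modulo $\mm_A$. So the $v_i$ lift to a basis of $H''_F$. By (1.5.1), the right-hand side of (1.2.1) defines a $\theta$-stable filtration $W$. It reduces to $V$ modulo $\mm_A$, so $\theta-\al$ is nilpotent on $\Gr_W^{\al}$. Thus $W=V$, and the basis is adapted.

It follows that $(T_{\C}^{\rm an},\tau)\to(P,f)$ factors through $S_P$. If $F$ is $V$-constant over $A$, then (1.2.1) shows that every adapted basis over $\bar A$ lifts to an adapted basis over $A$. The morphism $(T_{\C}^{\rm an},\tau)\to S_P$ is therefore smooth, and we conclude by Remark~1.4\,(i).

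\sect{2. Deformations which are locally trivial on a modification}
In this section we obtain $V$-constant deformations from the direct image theorem for Hodge modules.
\msn
{\bf 2.1.~The graph construction.} Let $X$ be a small ball around $0\in\C^{n+1}$, and $B=\OO_X[\dd_t]\,\delta(t-f)$. Let $V$ be the Kashiwara-Malgrange filtration of $B$, indexed so that $\dd_tt-\al$ is nilpotent on $\Gr_V^{\al}B$. Its terms are $\D_X$-submodules. For a deformation $F$ over $A$, put $\delta(t-F)=e^{(f-F)\dd_t}\delta(t-f)$. The $\D_X$-module $B_A=B\otimes A$ has the two filtrations
$$V^{\al}B_A=V^{\al}B\otimes A,\qquad\Fil_pB_A=\textstyle\bigoplus_{i\les p}\,(\OO_X\otimes A)\,\dd_t^i\delta(t-F).$$
Only the second one depends on $F$. For $A=\C$ it is the Hodge filtration, up to a shift.

On the stalk at $0$, define $\kappa:B\to G_f$ by $\kappa(g\,\dd_t^i\delta(t-f))=u^{-i}[g\,\rd x]$. This map preserves $V$. Moreover, for $p\in\N$ and $\ga\in(0,1]$,
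$$u^p\kappa\ \hbox{ induces a surjection }\ \Fil_pB\cap V^{\ga}B\to V^{p+\ga}\Om_f.\leqno(2.1.1)$$
This is the statement that $V$ on $\Om_f$ is the quotient of the microlocal $V$-filtration of \cite{Sa3}, see \cite[Proposition~1.4]{JKSY}. Comparing the definition of $\delta(t-F)$ with (1.1.2), we also get
$$u^p\kappa\,(\Fil_pB_A\cap V^{\ga}B_A)\subset\Phi(H''_F\cap V^{p+\ga}G_F).\leqno(2.1.2)$$
\msn
{\bf Proposition~2.2.} {\it Let $\pi:Y\to X$ be a projective bimeromorphic morphism with $Y$ smooth. Assume that near each point of $\pi^{-1}(0)$ there is a vector field $\xi$ with coefficients in $\OO_Y\otimes\mm_A$ such that $e^{\xi}(\pi^*f)=\pi^*F$. Then $F$ is $V$-constant.}
\msn
{\it Proof.} Fix $p\in\N$ and $\ga\in(0,1]$. Sheaves on $X$ will be replaced by their stalks at $0$. By Lemma~1.2\,(b), (2.1.1) and (2.1.2), it is enough to lift the elements of $\Fil_pB\cap V^{\ga}B$ to $\Fil_pB_A\cap V^{\ga}B_A$.

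Define $B'$, $B'_A$ on $Y$ as in 2.1, using $\pi^*f$ and $\pi^*F$. Put $Q_A=B_A/V^{\ga}B_A$ and $Q'_A=B'_A/V^{\ga}B'_A$, with the quotient filtrations $\Fil$. We omit the index $A$ when $A=\C$. The differential operator $e^{\xi}$ preserves $V$ on $B'_A$, and sends $g\,\dd_t^i\delta(t-\pi^*f)$ to $e^{\xi}(g)\,\dd_t^i\delta(t-\pi^*F)$. So $(Q'_A,\Fil)$ is locally isomorphic to $(Q',\Fil)\otimes A$ as a filtered sheaf of $A$-modules. This gives exact sequences
$$0\to\Fil_qQ'\buildrel\ep\over\longrightarrow\Fil_qQ'_A\to\Fil_qQ'_{\bar A}\to 0\quad(q\in\Z).\leqno(2.2.1)$$

For a filtered left $\D_Y$-module $L$, the direct image is
$$\pi_+L={\bf R}\pi_*\bigl(\Om_Y^{\bullet}\otimes_{\OO_Y}L\otimes_{\OO_Y}\pi^*\D_X\bigr)[n+1].$$
We normalize its filtration so that the term of highest degree has the tensor product filtration. Pull-back of forms defines a morphism
$$a:B\to\Hc^0\pi_+B',\qquad m\mapsto[\pi^*\rd x\otimes\pi^*m\otimes 1].$$
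It is clear from this formula that $a\otimes{\rm id}_A$ respects the filtrations $\Fil$ defined by $F$.

We need two facts for $A=\C$, see \cite[3.3.17 and 5.3.1]{Sa1}. First, the bifiltered complex $\pi_+(B';\Fil,V)$ is bistrict, and $V$ induces the Kashiwara-Malgrange filtration on its cohomology. Second, by the strict support decomposition, $a$ is the inclusion of a direct factor of filtered $\D_{X\times\C}$-modules. Put
$$N=\Hc^0\pi_+Q',\qquad N_{p,A}=\Hc^0\Fil_p\pi_+Q'_A,\qquad N_p=N_{p,\C}.$$
The two facts imply that $N=\Hc^0\pi_+B'/V^{\ga}$, that $N_p\to N$ is injective, and that the induced map $a:Q\to N$ satisfies
$$a^{-1}(N_p)=\Fil_pQ.\leqno(2.2.2)$$

Without its filtration, $Q'_A$ is the $\D_Y$-module $Q'\otimes A$. Hence $\Hc^0\pi_+Q'_A=N\otimes A$. We claim that
$$N_{p,A}\to N\otimes A\ \hbox{ is injective, and }\ N_{p,A}\cap\ep N=\ep N_p.\leqno(2.2.3)$$
Suppose that $c\in N_{p,A}$ maps into $\ep N$. By induction on the length, its image in $N_{p,\bar A}$ vanishes. The cohomology sequence obtained from (2.2.1) shows that $c$ comes from some $c_0\in N_p$. The image of $c$ in $N\otimes A$ is then $\ep c_0$, and both parts of (2.2.3) follow.

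From (2.2.2) and (2.2.3) we get $\Fil_pQ_A\cap\ep Q=\ep\,\Fil_pQ$. Now take an element of $\Fil_pB_{\bar A}\cap V^{\ga}B_{\bar A}$, and lift it to $m\in\Fil_pB_A$. The image of $m$ in $Q_A$ lies in $\ep Q$. So it is also the image of $\ep m_0$ for some $m_0\in\Fil_pB$, and $m-\ep m_0$ is a lift belonging to $\Fil_pB_A\cap V^{\ga}B_A$. The proposition follows by induction.

\sect{3. Superisolated singularities}
In this section we prove Theorem~3, whose hypotheses are assumed throughout.
\msn
{\bf Notation~3.1.} Let $\mm\subset\C\{x\}$ be the maximal ideal, and $\pi:Y\to X$ the blow-up of the origin. We identify the exceptional divisor with $\PP^2$. At a singular point of $C$, put $r=2$ for a node and $r=3$ for a cusp, and
$$h=y^2+z^r,\qquad\beta_l=\tfrac12+\tfrac{l+1}{r}\quad(0\les l\les r-2).$$
Thus $\beta_l\in\{5/6,1,7/6\}$. The degree of a polynomial form is defined by $\deg x_i=\deg\rd x_i=1$.
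\msn
{\bf Lemma~3.2.} {\it Assume that $F$ satisfies $(0.4)$. At each $p\in\PP^2$ there are local coordinates $w,y,z$ on $Y$ over $A$, with $w$ generating the ideal of $\PP^2\times\Spec A$, such that $\pi^*F$ is}
$$w^d\ \ (p\notin C),\qquad w^dy\ \ (p\in C_{\rm reg}),\qquad w^dh+w^{d+1}\ \ (p\in{\rm Sing}\,C).$$
\noindent
{\it Proof.} The first two cases are immediate. In the third, (0.4) gives $\pi^*F=e_1w^dh+e_2w^{d+1}$ with $e_1$ a unit. Also $e_2$ is a unit, since $f_{d+1}(p)\ne 0$. Absorb $e_2$ into $w$, and then absorb the unit in front of $h$ into $y$ and $z$.
\par\medskip
These coordinates differ from their reductions modulo $\mm_A$ by an automorphism of the form $e^{\xi}$. So Proposition~2.2 shows that (0.4) implies $V$-constancy. The remainder of the section is devoted to the converse.
\msn
{\bf Lemma~3.3.} {\it If $3\les k\les 5d/6$ and $g\in\mm^{k-3}$, then $[g\,\rd x]\in V^{k/d}G_f$. In particular $\al_1\ges 3/d$.}
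\msn
{\it Proof.} By \cite{BS}, $g\,\delta(t-f)$ belongs to $V^{k/d}B$ if $|g|^2|f|^{-2c}$ is locally integrable for all $0<c<k/d$. We check this on $Y$, where $\pi^*(g\,\rd x)$ is divisible by $w^{k-1}$. By Lemma~3.2, only the singular points of $C$ need attention. There the integrand is bounded by a multiple of $|w|^{-2a}|w+h|^{-2c}$ with $0\les a<1$. Its integral in $w$ is $O(|h|^{-2c})$, as one sees by treating the regions $|w+h|\ges|h|/2$ and $|w+h|<|h|/2$ separately. Finally $|h|^{-2c}$ is integrable, since $c<5/6$.
\par\medskip
Consider the finite-dimensional vector space
$$H=\Om^3_{\C[x]}\big/(\rd-\rd f_d\wedge)\,\Om^2_{\C[x]}.$$
Part (i) of the next lemma goes back to \cite{Es}, and (ii) is an instance of the calculation of the pole order spectral sequence in \cite{DS}. We include direct proofs.
\msn
{\bf Lemma~3.4.} {\it Let $\om=g\,\rd x$ be homogeneous of degree $k$, with $[\om]=0$ in $H$.

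{\rm(i)} If $k\les 5d/6$, or if $k\les d$ and $g$ vanishes at the cusps, then $g=0$.

{\rm(ii)} If $k\in\{d+1,d+2\}$ and $g$ lies in $(\dd f_d)$ at every point of $\C^3\setminus\{0\}$, then $g\in(\dd f_d)$.}
\msn
{\it Proof.} (i) Let $S=\{f_d=1\}$, and let $\iota$ be the contraction with $\sum_ix_i\dd_{x_i}$. For a $2$-form $\eta$ of degree $j$, the restrictions of $\iota\,\rd\eta$ and $\iota(\rd f_d\wedge\eta)$ to $S$ are cohomologous to $j\eta$ and $d\cdot\eta$ respectively. So $\om\mapsto\Gamma(k/d)\,[\iota\om|_S]$ defines a map $H\to H^2(S,\C)$.

The form $\iota\om|_S$ is the pull-back of the multivalued form $f_d^{-k/d}\iota\om$ by the finite covering $S\to\PP^2\setminus C$. On the minimal embedded resolution of $C$, the latter form has order at least
$$-k/d,\qquad 1-2k/d,\qquad 2-3k/d,\qquad 4-6k/d$$
along the components of the total transform with multiplicities $1,2,3,6$ respectively. The last bound improves by at least $1$ if $g$ vanishes at the cusp. Under our hypotheses all orders are thus $\ges-1$, and $\iota\om|_S$ is logarithmic on a normal crossing compactification of $S$. Logarithmic forms inject into cohomology by \cite[3.2.13]{De}. Hence $g=0$.

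(ii) Write $\om=(\rd-\rd f_d\wedge)\sum_{j\les J}\eta_j$ with $\deg\eta_j=k+jd$. If $J<0$, then $\om=-\rd f_d\wedge\eta_{-1}$ and we are done. So assume $J\ges 0$. We show that $J$ can be lowered. Comparing degrees, we find that $\rd f_d\wedge\eta_J=0$, and that $\rd\eta_J\in\rd f_d\wedge\Om^2$ locally on $\C^3\setminus\{0\}$.

Over a singular point of $C$, choose coordinates $w\ne 0,y,z$ on $\C^3\setminus\{0\}$, of degrees $1,0,0$, such that $f_d=w^dh$. The Jacobian ideal is $(y,z^{r-1})$ there. Put
$$\zeta=w\dd_w-d\bigl(\tfrac12y\dd_y+\tfrac1rz\dd_z\bigr),\qquad\sigma=\tfrac{\rd w}{w}\wedge\rd y\wedge\rd z,\qquad K=k+Jd.$$
The fields $\zeta,\dd_y,\dd_z$ form a frame, $\zeta f_d=0$, and $\dd_yh,\dd_zh$ is a regular sequence. Hence there are constants $c_l$ such that
$$\eta_J\equiv\textstyle\sum_{l\les r-2}\,c_l\,w^Kz^l\,\iota_{\zeta}\sigma\ \ {\rm mod}\ \ \rd f_d\wedge\Om^1.$$
Differentiating, we get
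$$\rd\eta_J\equiv\textstyle\sum_{l\les r-2}\,c_l\,(K-d\beta_l)\,w^Kz^l\,\sigma\ \ {\rm mod}\ \ \rd f_d\wedge\Om^2.$$
Since $d\ges 13$, we have $d+2<7d/6<2d$, and so $K\ne d\beta_l$. Thus all $c_l$ vanish.

It follows that the class of $\eta_J$ in $\Om^2_{\C[x]}/\rd f_d\wedge\Om^1_{\C[x]}$ is supported at the origin. As $(\dd f_d)$ has height at least $2$, the Koszul complex gives a free resolution of length $2$ of this module. The module therefore has positive depth, and $\eta_J=\rd f_d\wedge\eta'$ with $\eta'$ homogeneous. Adding $(\rd-\rd f_d\wedge)\eta'$ to $\sum_j\eta_j$ lowers $J$, as required.
\msn
{\bf 3.5.~The period of the tangent cone.} For a homogeneous $3$-form $\om$ of degree $k$, put
$$\la_0(\om)=[\om]\,u^{k/d}\in H((u^{1/d})).$$
We extend $\la_0$ linearly over $A[u,u^{-1}]$, and by continuity for the grading in which $\deg u=d$. It vanishes on the image of $u\rd-\rd f_d\wedge$. Applying this to $\iota\om$ gives $\la_0(f_d\,\om)=u^2\dd_u\la_0(\om)$.

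Let $F$ be any deformation of $f$. Each term of $(f_d-F)/u$ has positive degree or is nilpotent. We can therefore define
$$\Lambda_0:G_F\to H\otimes A((u^{1/d})),\qquad[\om]\mapsto\la_0\bigl(e^{(f_d-F)/u}\om\bigr).$$
This map transforms $\theta$ into $u\dd_u$. By (1.1.1),
$$\Lambda_0(v)\ \hbox{has order}\ges\al\ \hbox{in $u$ for}\ v\in V^{\al}G_F.\leqno(3.5.1)$$
\msn
{\bf 3.6.~The period at a singular point of $C$.} Put
$$T_1=w^{d+1},\qquad T_2=w^dy^2,\qquad T_3=w^dz^r,\qquad q=T_1+T_2+T_3.$$
The entire function $\chi(a)=e^{\pi\sqrt{-1}\,a}/\Gamma(1-a)$ satisfies $\chi(a+1)=a\,\chi(a)$, and vanishes exactly at the positive integers. Write a Laurent monomial as $w^iy^jz^l=T^a=T_1^{a_1}T_2^{a_2}T_3^{a_3}$, where
$$a_2=\frac j2,\qquad a_3=\frac lr,\qquad a_1=\frac{i-d(a_2+a_3)}{d+1}.$$
With $\sigma_0=\rd w\wedge\rd y\wedge\rd z/wyz$, define
$$\la(T^a\sigma_0)=\chi(a_1)\chi(a_2)\chi(a_3)\,u^{|a|},\qquad|a|=a_1+a_2+a_3=\frac{i+j/2+l/r}{d+1}.\leqno(3.6.1)$$
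Let $\vartheta_1,\vartheta_2,\vartheta_3$ be the vector fields dual to the $\rd T_{\nu}/T_{\nu}$. We have
$$(u\rd-\rd q\wedge)(T^a\iota_{\vartheta_{\nu}}\sigma_0)=(ua_{\nu}-T_{\nu})\,T^a\sigma_0,$$
and $\la$ vanishes on this form. So $\la$ vanishes on the image of $u\rd-\rd q\wedge$, and $\la(q\,\om)=u^2\dd_u\la(\om)$ for monomial forms $\om$. By linearity and continuity, $\la$ extends to forms with coefficients in $A[[w,y,z]]((u))$.

Consider a form $\om=e\,w^{i-1}\rd w\wedge\rd y\wedge\rd z$ with $e\in A[[w,y,z]]$. By (3.6.1),
$${\rm ord}_u\,\la(\om)\ges(i+5/6)/(d+1).\leqno(3.6.2)$$
In the opposite direction, assume that $A=\C$, $i\les 11d/6$, and $e|_{w=0}\notin(y,z^{r-1})$. Then
$${\rm ord}_u\,\la(\om)\les(i+7/6)/(d+1).\leqno(3.6.3)$$
To see this, let $z^l$ be the lowest power of $z$ occurring in $e$, so that $l\les r-2$. It contributes the exponent $(i+\beta_l)/(d+1)$, and every other monomial of $e$ contributes a larger one. For this term $a_2,a_3<1$, and $a_1=(i-d\beta_l)/(d+1)<1$. So its coefficient is nonzero.
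\msn
{\bf 3.7.~End of the proof of Theorem~3.} Let $F$ be $V$-constant over $A$. By induction on the length we may assume, after a translation, that its reduction $\bar F$ over $\bar A$ satisfies (0.4).

At a singular point $p$ of $C$, take the coordinates of Lemma~3.2 for $\bar F$. Lift them to coordinates $w,y,z$ over $A$, with $w$ again generating the ideal of the exceptional divisor. Then
$$\pi^*F=q+\ep\psi\quad\hbox{with}\quad\psi\in\C\{w,y,z\}.$$
By 3.6, the formula
$$\Lambda_p([\om])=\la\bigl(e^{(q-\pi^*F)/u}\pi^*\om\bigr)=\la(\pi^*\om)-\ep u^{-1}\la(\psi\,\pi^*\om)$$
defines a map on $G_F$ which transforms $\theta$ into $u\dd_u$. So (3.5.1) also holds for $\Lambda_p$.

Let $3\les k\les 5d/6$. Suppose that $\om\in\Om^3_A[[u]]$ and $g\in\C\{x\}$ satisfy
$$[\om]\in V^{k/d}G_F,\qquad\om\in(\mm^{k-3},u)\,\Om^3_A[[u]],\qquad\om\equiv g\,\rd x\ \ {\rm mod}\ \mm_A.\leqno(3.7.1)$$
Then $\la(\pi^*\om)$ has order $\ges k/d$ by (3.6.2), because $(k+5/6)/(d+1)\ges k/d$. The same bound holds for $\Lambda_p([\om])$. Since $\ep\mm_A=0$, we conclude that
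$${\rm ord}_u\,\la\bigl(\psi\,\pi^*(g\,\rd x)\bigr)\ges 1+k/d.\leqno(3.7.2)$$
\msn
{\it Step~1: the terms of degree $<d$.} The sum of these terms of $F$ is $\ep\phi$ for some $\phi\in\C[x]$, and $\psi\equiv\pi^*\phi$ modulo $w^d$. Suppose that $\phi\ne 0$, and let $\phi_j$ be its homogeneous part of lowest degree $j<d$.

By Lemmas~1.2 and 3.3 we have $H''_F\subset V^{3/d}G_F$. So $\om=\rd x$ satisfies (3.7.1) with $k=3$. If $\phi_j$ did not lie in the Jacobian ideal of $C$ at $p$, then (3.6.3) with $i=j+3\les d+2$ would give
$${\rm ord}_u\,\la(\psi\,\pi^*\rd x)\les 1+\frac{13/6}{d+1}<1+\frac3d,$$
contradicting (3.7.2). Hence $\phi_j$ lies in $(\dd f_d)$ at every point of $\C^3\setminus\{0\}$.

On the other hand,
$$\Lambda_0([\rd x])=-\ep\,[\phi_j\,\rd x]\,u^{(j+3)/d-1}+(\hbox{terms of higher order}).$$
The exponent shown is smaller than $3/d$. So $[\phi_j\,\rd x]=0$ in $H$ by (3.5.1). Lemma~3.4 now forces $j=d-1$ and $\phi=\sum_ic_i\,\dd f_d/\dd x_i$ with $c_i\in\C$. The translation $x\mapsto x-\ep c$ removes $\ep\phi$, and does not change $\bar F$.
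\msn
{\it Step~2: the terms of degree $d$.} We may now assume $F\in\mm^d\otimes A$, so that $\psi=w^d\psi'$. Put $k=\lceil d/2\rceil$. Choose a homogeneous polynomial $g$ of degree $k-3$ which vanishes at no singular point of $C$. By Lemma~3.3 and $V$-constancy, there is $\om\in\Om^3_A[[u]]$ satisfying the first and third conditions of (3.7.1).

We claim that the second condition holds as well. Otherwise the homogeneous part $\om_j\ne 0$ of $\om$ of lowest degree has degree $j<k$, where $\deg u=d$. It does not involve $u$, and the coefficient of $u^{j/d}$ in $\Lambda_0([\om])$ is $[e^{f_d-F_d}\om_j]$. The map
$$A[x]_{j-3}\,\rd x\to H\otimes A,\qquad\om_j\mapsto[e^{f_d-F_d}\om_j]$$
between free $A$-modules is injective modulo $\mm_A$ by Lemma~3.4\,(i), and hence is injective. So the coefficient is nonzero, which contradicts (3.5.1).

Thus (3.7.2) holds. If $\psi'|_{w=0}\notin(y,z^{r-1})$, then (3.6.3) with $i=d+k$ would give
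$${\rm ord}_u\,\la\bigl(\psi\,\pi^*(g\,\rd x)\bigr)\les 1+\frac{k+1/6}{d+1}<1+\frac kd,$$
the last inequality being equivalent to $k>d/6$. Therefore $\psi'|_{w=0}\in(\dd_yh,\dd_zh)$. The curve $\{F_d=0\}$ has the local equation $h+\ep\psi'|_{w=0}$, which can now be transformed into $h$ by a change of $y,z$. So $F$ satisfies (0.4), and Theorem~3 is proved.

\sect{4. Realization of local structures}
In this section we deduce Theorem~1 and Corollary~1, and give an example.
\msn
{\bf 4.1.~Severi schemes.} For a plane curve $C$ with nodes and cusps, the locally trivial embedded deformations are represented by a subgerm $\Sigma_C$ of the projective space of curves of the same degree, see \cite{Wa2}. It is the germ at $C$ of the Severi scheme. Vakil \cite[Main Theorem~1.1]{Vak} proved that these schemes satisfy Murphy's law. In characteristic zero this says that, for any scheme $Z$ of finite type over $\Q$ and any $z\in Z(\C)$, there is $C$ such that $\Sigma_C$ has the same type as $(Z_{\C}^{\rm an},z)$. Nilpotents are included in this statement.

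We may arrange that $\deg C\ges 13$. Indeed, let $L$ be a general line. The branches of a trivially deformed node do not depend on the trivialization, because all derivations of a node preserve its branches. So a locally trivial deformation of $C\cup L$ is the same thing as a locally trivial deformation of $C$ together with a deformation of $L$. Thus $\Sigma_{C\cup L}\cong\Sigma_C\times(\C^2,0)$.
\msn
{\bf Proposition~4.2.} {\it If $f$ is a polynomial as in Theorem~$3$, then $S_{\mu}(f)$ has the same type as $\Sigma_C$.}
\msn
{\it Proof.} For $N\gg 0$, let $P$ be the space of polynomials of degree $\les N$, and put $P'=P\cap\mm^d$. Let $\Sigma'\subset(P',f)$ be the inverse image of $\Sigma_C$ under the submersion $F\mapsto\{F_d=0\}$. The partial derivatives of $f_d$ are linearly independent, since $C$ has no point of multiplicity $d$. Hence
$$(\C^3,0)\times(P',f)\to(P,f),\qquad(c,F)\mapsto F(x+c)$$
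is a closed embedding of germs. By Theorem~3 and Remark~1.4\,(i), the image of $(\C^3,0)\times\Sigma'$ has the same $A$-points as $S_P$ for every $A$. These two subgerms therefore coincide, which proves the assertion.
\msn
{\bf 4.3.~Proofs of Theorem~1 and Corollary~1.} The ``only if'' part of Theorem~1 is Proposition~1.5. Conversely, given $(Z,z)$, choose $C=\{f_d=0\}$ as in 4.1, with $d\ges 13$. Let $\ell$ be a linear form vanishing at no singular point of $C$, and put
$$f=f_d(x_0,x_1,x_2)+\ell(x_0,x_1,x_2)^{d+1}+x_3^2+\cdots+x_n^2.$$
By Proposition~4.2 and Remark~1.4\,(iii), $S_{\mu}(f)$ has the same type as $(Z_{\C}^{\rm an},z)$.

For Corollary~1, take $n=2$ and $Z=\Spec\Q[y_1,\dots,y_e]/(y_1,\dots,y_e)^m$. The smoothness of the reduction, the nilpotency index of the nilradical, and the difference between the embedding dimension and the dimension depend only on the type. So the corollary follows from Theorem~1 and (0.2).
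\msn
{\bf Example~4.4.} Wahl \cite{Wa2} constructed a curve $C$ of degree $104$, with $3636$ nodes and $900$ cusps, for which $\Sigma_C$ is not reduced. By Proposition~4.2, the canonical complex structure is not reduced for the corresponding function $f=f_{104}+\ell^{105}$. Its Milnor number is $103^3+3636+2\cdot 900=1098163$.

\end{document}
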